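\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newcommand{\A}{\mathrm{A}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Cay}{\mathrm{Cay}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\NP}{\mathrm{NP}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem*{remark}{Remark}

\numberwithin{equation}{section}
\numberwithin{table}{section}

\begin{document}

\title[Cayley graphs and exact factorizations]{The Recognition of Cayley Graphs and Exact Factorizations}
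\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that Cayley graphs cannot be recognized in polynomial time, or even in quasipolynomial time, unless every problem in NP can be solved in subexponential time. We also prove that it is NP-complete to decide whether a transitive permutation group has a regular subgroup, that is, whether its point stabilizer is a factor of an exact factorization. The first construction is then used to give graphs with more than quasipolynomially many inequivalent Cayley representations.
\end{abstract}

\maketitle

\section{Introduction}

Subgroups $H$ and $K$ of a finite group $G$ form an \emph{exact factorization} $G=HK$ if every element of $G$ is uniquely a product $hk$ with $h\in H$ and $k\in K$. When $G$ is a transitive permutation group with point stabilizer $K$, this says that $H$ is a \emph{regular} subgroup. By a theorem of Sabidussi~\cite{Sabidussi}, a graph is a \emph{Cayley graph} precisely when its automorphism group has a regular subgroup. Much of the interest in exact factorizations comes from the following problem.

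\begin{problem}\label{Prb}
Is there an efficient way to decide whether a graph is a Cayley graph, or whether a transitive permutation group has a regular subgroup?
\end{problem}

For almost simple groups the regular subgroups are known explicitly. Their classification began with Wiegold and Williamson~\cite{WW}, was continued by Liebeck, Praeger and Saxl~\cite{LPS}, Li and Xia~\cite{LX} and Burness and Li~\cite{BL}, and was completed by Li, Wang and Xia~\cite{LWX}. There are also positive answers when the regular subgroup is prescribed. Evdokimov and Ponomarenko~\cite{EP} recognize Cayley graphs of cyclic groups in polynomial time, Nedela and Ponomarenko~\cite{NP} do the same for abelian groups of order $4p$ with $p$ prime, and Muzychuk and Ponomarenko~\cite{MP} find the regular cyclic subgroups of any permutation group, up to conjugacy, in polynomial time.

A function of $n$ is \emph{quasipolynomial} if it is at most $2^{(\log n)^{O(1)}}$. Babai's algorithm~\cite{Babai2016} finds the automorphism group of an $n$-vertex graph in quasipolynomial time, and so decides vertex-transitivity in that time. One might expect the same for the Cayley property. Our main result shows that a vertex-transitive graph can encode an instance of $3$-colouring that is too large for this, namely larger than any power of $\log n$.

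\begin{theorem}\label{ThmGraph}
There is an algorithm which, given a graph $\Sigma$ with $N$ vertices, constructs a vertex-transitive graph $\Gamma$ with $n$ vertices and a group $R$ of order $n$, in time polynomial in $n$, such that
\[
\log n\leqslant2^{O(\sqrt{\log N\log\log N})}
\]
and the following hold:
\begin{enumerate}[{\rm(a)}]
\item if $\Sigma$ is $3$-colourable, then $\Gamma$ is a Cayley graph of $R$;
\item if $\Sigma$ is not $3$-colourable, then $\Gamma$ is not a Cayley graph of any group.
\end{enumerate}
\end{theorem}

The recognition of Cayley graphs lies in $\NP$, so an unconditional superpolynomial lower bound would imply $\mathrm{P}\neq\NP$. A standard assumption is the \emph{Exponential Time Hypothesis}, which implies that $3$-col\-our\-abil\-ity of $N$-vertex graphs cannot be decided in time $2^{o(N)}$ (see~\cite{IPZ}). Put
\[
\Lambda(n)=\frac{\log\log n}{\log\log\log n}.
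\]

\begin{corollary}\label{CorLower}
\begin{enumerate}[{\rm(a)}]
\item If Cayley graphs can be recognized in quasipolynomial time, then every problem in $\NP$ can be solved in time $2^{N^{o(1)}}$ on inputs of length $N$.
\item Under the Exponential Time Hypothesis, there is a constant $c>0$ such that no algorithm recognizes Cayley graphs on $n$ vertices in time $O(2^{(\log n)^{c\Lambda(n)}})$.
\end{enumerate}
Both statements remain true if the input is a vertex-transitive graph given with generators of its automorphism group. They also remain true for the problem of deciding whether a graph is a Cayley graph of a group given by its multiplication table.
\end{corollary}

In particular, under the Exponential Time Hypothesis, recognizing Cayley graphs is strictly harder than testing graph isomorphism. For permutation groups given by generators we determine the complexity exactly.

\begin{theorem}\label{ThmGroup}
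It is $\NP$-complete to decide whether a transitive permutation group has a regular subgroup. This holds even for $2$-groups of derived length at most $3$, and it also holds if the regular subgroup is required to be elementary abelian.
\end{theorem}

To our knowledge, no hardness result was previously known for either part of Problem~\ref{Prb}. The closest results are those of Lubiw~\cite{Lubiw} and of Cameron and Wu~\cite{CW}, that the existence of a fixed-point-free element is $\NP$-complete for automorphism groups of graphs and for permutation groups, respectively. These depend on intransitivity, since a nontrivial transitive group always has such an element.

The first row of the classification in~\cite{LWX} contains the exact factorizations $\A_n=H\A_{n-1}$ with $H$ an unspecified regular group. The next corollary shows that it is hard to locate these inside a given factorization.

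\begin{corollary}\label{CorAlt}
Given a factorization $\A_n=HK$, it is $\NP$-hard to decide whether there is an exact factorization $\A_n=H_0K_0$ with $H_0\leqslant H$ and $K_0\leqslant K$.
\end{corollary}

Conjugacy classes of regular subgroups of $\Aut(\Gamma)$ correspond to the inequivalent representations of $\Gamma$ as a Cayley graph (see~\cite{Babai1977}), and the algorithms in~\cite{EP,NP} list the relevant classes. As another application of our construction, we show, with no complexity assumption, that no such listing is possible in quasipolynomial time in general.

\begin{theorem}\label{ThmCount}
There is a constant $c>0$ such that, for infinitely many $n$, the automorphism group of some $n$-vertex graph has at least $2^{(\log n)^{c\Lambda(n)}}$ regular subgroups that are isomorphic and pairwise nonconjugate.
\end{theorem}

\begin{remark}
We do not prove that recognizing Cayley graphs is $\NP$-complete, since $n$ is not polynomial in $N$ in Theorem~\ref{ThmGraph}. Proposition~\ref{PropPIR} explains an obstacle: a substantially better bound of the same kind would improve the private information retrieval scheme of Dvir and Gopi~\cite{DG}.
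\end{remark}

The proofs draw on several earlier ideas. The pairing of a polynomial over $\bbF_2$ with a polynomial over $\bbZ$ in~\eqref{EqnPoly} is adapted from Frankl and Wilson~\cite{FW}. Its use to hide much information in few coordinates follows the use of Grolmusz's set systems~\cite{Grolmusz} in~\cite{DG}. Nonlinear changes of coordinates were used to produce nonconjugate regular subgroups by Muzychuk~\cite{Muzychuk} and Somlai~\cite{Somlai}. The encoding of colourings by inner products in Section~\ref{SecGroup} is in the spirit of Peeters~\cite{Peeters}.

Section~\ref{SecPre} contains four elementary lemmas. Theorem~\ref{ThmGraph} and Corollary~\ref{CorLower} are proved in Section~\ref{SecGraph}, the main steps being Propositions~\ref{PropTrans}, \ref{PropYes} and~\ref{PropNo}. Section~\ref{SecGroup}, which is independent of Section~\ref{SecGraph}, proves Theorem~\ref{ThmGroup} and Corollary~\ref{CorAlt}. In Section~\ref{SecCount} we count regular subgroups and prove Theorem~\ref{ThmCount}.

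\section{Preliminaries}\label{SecPre}

Graphs are finite, simple and undirected, logarithms are to base $2$, and $[s]=\{1,\dots,s\}$. Permutations are composed from left to right. The Cayley graph $\Cay(R,S)$ joins $x\in R$ to $gx$ for each $g\in S$, so that $R$ acts on it by right multiplication. We use the fact that the centralizer in $\Sym(Y)$ of a transitive group on $Y$ is semiregular.

\begin{lemma}\label{LemCentral}
Let $R$ be a finite $2$-group with a normal subgroup $K$ such that $R/K$ is abelian. Then $r^{|K|^2}$ is central in $R$ for every $r\in R$.
\end{lemma}

\begin{proof}
The cycles of $r$ acting on $K$ by conjugation have $2$-power length at most $|K|$. Hence $c=r^{|K|}$ centralizes $K$. Every conjugate of $c$ has the form $ck$ with $k\in K$, and $(ck)^{|K|}=c^{|K|}$.
\end{proof}

A \emph{structure} $X=(V;E_0,\dots,E_m)$ is a finite set with a list of binary relations, and $\Aut(X)$ consists of the permutations of $V$ that preserve each $E_i$. The next lemma turns a structure into a graph.

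\begin{lemma}\label{LemGraph}
Let $X=(V;E_0,\dots,E_m)$ be a structure with $m\geqslant1$ and $E_0$ symmetric. Suppose that all in-valencies and out-valencies of all the $E_i$ lie between $2$ and $\Delta$, where $|V|>(4m+6)\Delta$. Let $C$ be the dihedral group of order $4m+4$, generated by involutions $a$ and $b$. Let $\Gamma(X)$ be the graph on $V\times C$ with the following edges, for all $c\in C$:
\begin{enumerate}[{\rm(i)}]
\item $(v,c)\sim(v',c)$ for $v\neq v'$;
\item $(v,c)\sim(v,ac)$ and $(v,c)\sim(v,bc)$;
\item $(v,c)\sim(v',abac)$ for $(v,v')\in E_0$;
\item $(v,c)\sim(v',(ab)^ic)$ for $(v,v')\in E_i$ and $i\in[m]$.
\end{enumerate}
Then $\Aut(\Gamma(X))=\Aut(X)\times C$. In particular, $\Gamma(X)$ is a Cayley graph if and only if $\Aut(X)$ has a regular subgroup.
\end{lemma}

\begin{proof}
Clearly $\Aut(X)\times C$ acts on $\Gamma(X)$. Call the sets $V\times\{c\}$ layers. A vertex has at most $(2m+2)\Delta$ neighbours outside its layer, so two vertices in different layers have at most $(4m+4)\Delta$ common neighbours. Two vertices in the same layer have at least $|V|-2$, which is more. Thus automorphisms permute the layers.

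The elements $a$, $b$, $aba$, $bab$ and $(ab)^{\pm i}$ with $i\in[m]$ are distinct. Hence the edges between two layers form a perfect matching only in case~(ii), and the pairs of layers joined in this way form the cycle $\Cay(C,\{a,b\})$. An automorphism fixing the layer of $1$ acts on this cycle trivially or as a reflection. The reflection interchanges $aba$ and $bab$, and is impossible because only the first of these layers has edges to the layer of $1$. So the automorphism fixes every layer. By~(ii) it induces the same permutation of $V$ on all layers, and by~(iii) and~(iv) this permutation lies in $\Aut(X)$. This determines $\Aut(\Gamma(X))$.

If $R\leqslant\Aut(X)$ is regular, then so is $R\times C$. Conversely, in a regular subgroup of $\Aut(X)\times C$, the stabilizer of a layer is a regular subgroup of $\Aut(X)$.
\end{proof}

Now consider words of a fixed length $l$ over the alphabet $[s]$, and let $\delta$ denote the Hamming distance. A \emph{monomial of degree $e$} is the indicator function of having prescribed letters in $e$ prescribed positions. There are at most $(1+ls)^e$ monomials of degree at most $e$. A function from a set of words to $\bbZ$ or $\bbF_2$ has \emph{degree at most $e$} if it is a linear combination of these monomials. The degree of a product is at most the sum of the degrees, and $z\mapsto\delta(y,z)$ has degree at most $1$ for each word $y$.

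\begin{lemma}\label{LemLucas}
Let $q$ be a power of $2$, and let $y$ be a word. An $\bbF_2$-valued function of $z$ that depends only on $\delta(y,z)$ modulo $q$ has degree at most $q-1$.
\end{lemma}

\begin{proof}
For $0\leqslant i<q$, the parity of $\binom{j}{i}$ depends only on $j$ modulo $q$, by Lucas' theorem. These $q$ functions of $j$ are linearly independent, and so they span all functions $\bbZ/q\bbZ\to\bbF_2$. Finally, $\binom{\delta(y,z)}{i}$ has degree at most $i$, being the $i$th elementary symmetric function of the indicators of the conditions $z_p\neq y_p$.
\end{proof}

The last lemma makes the edges of a colouring problem short in the Hamming distance. All colourings are proper.

\begin{lemma}\label{LemLocal}
Let $s=2s_0+1\geqslant7$, and let $\Sigma$ be a graph with vertex set $[s]^{s_0}$. One can construct in polynomial time a graph $\Sigma^*$ without isolated vertices, whose vertices are words in $[s]^s$, such that adjacent words are at distance at most $2$ and the following hold. If $\Sigma^*$ is $3$-colourable, then so is $\Sigma$, and $\Sigma^*$ has at least as many $3$-colourings as $\Sigma$.
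\end{lemma}

\begin{proof}
The vertices of $\Sigma^*$ are the words $(u,v,i)$ with $u,v\in[s]^{s_0}$ and $i\in[6]$. For distinct $i,j\in[3]$ we join
\begin{itemize}
\item $(u,v,i)$ to $(u,v',j)$ whenever $\delta(v,v')\leqslant1$,
\item $(u,v,i+3)$ to $(u',v,j+3)$ whenever $\delta(u,u')\leqslant1$,
\item $(u,u,i)$ to $(u,u,j+3)$.
\end{itemize}
We also join $(u,v,1)$ to $(u,v,4)$ whenever $u$ and $v$ are adjacent in $\Sigma$.

A colouring $\chi$ of $\Sigma$ by $\bbZ/3\bbZ$ gives the colouring of $\Sigma^*$ in which $(u,v,i)$ has colour $\chi(u)+i$ for $i\leqslant3$ and $\chi(v)+i$ for $i\geqslant4$. This colouring determines $\chi$. Conversely, in a $3$-colouring, a vertex adjacent to two vertices of a triangle has the colour of the third. Hence the colour of $(u,v,1)$ depends only on $u$, the colour of $(u,v,4)$ depends only on $v$, and the two agree when $u=v$. The edges of the last kind show that this defines a colouring of $\Sigma$.
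\end{proof}

\section{Regular groups of automorphisms of graphs}\label{SecGraph}

This section is devoted to Theorem~\ref{ThmGraph}. We build a structure on $Q\times F$, where $Q$ is an abelian $2$-group and $F$ is a $2$-group of class $2$. The structure contains many pairs of noncommuting permutations, each acting on a quotient set. A regular subgroup must account for each pair by two independent vectors in $\bbF_2^2$, and the three nonzero vectors of $\bbF_2^2$ will be the three colours. We fix the following notation.

\begin{hypothesis}\label{Hyp}
Let $s$, $\Sigma$ and $\Sigma^*$ be as in Lemma~\ref{LemLocal}, and let $\calW$ be the vertex set of $\Sigma^*$. Let $q$ be the least power of $2$ with $q\geqslant\max\{8,\sqrt s\}$. For an integer $j$, let $\|j\|$ be the distance from $j$ to $q\bbZ$.
\end{hypothesis}

\subsection{Construction}\label{SubCon}
For $y\in\calW$, define $p_y\colon\calW\to\bbF_2$ and $P_y\colon\calW\to\bbZ$ by
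\begin{equation}\label{EqnPoly}
p_y(z)=1\iff\|\delta(y,z)\|\leqslant2,\qquad
P_y(z)=\prod_{1\leqslant j\leqslant s,\ \|j\|\leqslant6}\bigl(j-\delta(y,z)\bigr).
\end{equation}
By Lemma~\ref{LemLucas}, $p_y$ has degree at most $q$. As $s\leqslant q^2$, the product has at most $13q$ factors, so $P_y$ has degree at most $13q$. The value $P_0=P_y(y)$ does not depend on $y$, and $1\leqslant P_0\leqslant s^{13q}$.

Let $W$ be the space of pairs $w=(w_1,w_2)$ of functions $\calW\to\bbF_2$ of degree at most $q$. For $z\in\calW$, define linear functionals on $W$ by
\[
\ell_{z,1}(w)=w_1(z),\qquad\ell_{z,2}(w)=w_2(z),\qquad\ell_{z,3}=\ell_{z,1}+\ell_{z,2}.
\]
Let $I=\calW\times[2]$. A \emph{test} is a triple $\gamma=(z,z',\tau)$, where $z$ and $z'$ are adjacent in $\Sigma^*$ and $\tau\in[6]$. We regard the set $\calT$ of tests as a set of words of length $2s+1$. Table~\ref{Tab} attaches to each test two functionals $\ell_\gamma,\ell'_\gamma$ and two distinct indices $\alpha,\beta\in I$. When a test is under discussion, $\alpha$ and $\beta$ denote its indices.

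\begin{table}[htbp]
\caption{The data attached to a test $\gamma=(z,z',\tau)$}\label{Tab}
\begin{tabular}{|l|l|l|l|l|}
\hline
$\tau$ & $\ell_\gamma$ & $\ell'_\gamma$ & $\alpha$ & $\beta$\\
\hline
1 & $\ell_{z,1}$ & $\ell_{z,2}$ & $(z',1)$ & $(z',2)$\\
\hline
2 & $\ell_{z',1}$ & $\ell_{z,2}$ & $(z',1)$ & $(z',2)$\\
3 & $\ell_{z',1}$ & $\ell_{z,3}$ & $(z',1)$ & $(z',2)$\\
4 & $\ell_{z',2}$ & $\ell_{z,1}$ & $(z',1)$ & $(z',2)$\\
5 & $\ell_{z',2}$ & $\ell_{z,3}$ & $(z',1)$ & $(z',2)$\\
\hline
6 & $\ell_{z,1}$ & $\ell_{z,2}$ & $(z,1)$ & $(z',1)$\\
\hline
\end{tabular}
\end{table}

\emph{The group $F$.}
Let $Z$ be the space of functions $\calT\to\bbF_2$ of degree at most $4q$. For $w,w'\in W$, the function $w*w'\colon\gamma\mapsto\ell_\gamma(w)\ell'_\gamma(w')$ has degree at most $2q+1$, and so lies in $Z$. As $*$ is bilinear, the set $F=W\times Z$ is a group under
\[
(w,c)(w',c')=(w+w',\,c+c'+w*w').
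\]
Let $D=\bbF_2^2\times\bbF_2$ be the dihedral group of order $8$, with multiplication
\[
(t,c)(t',c')=(t+t',\,c+c'+t_1t'_2),
\]
and let $\kappa=(0,1)$ be its central involution. Two elements $(t,c)$ and $(t',c')$ have commutator $\kappa$ exactly when $t$ and $t'$ are linearly independent. For each test $\gamma$, the map
\[
\pi_\gamma\colon F\to D,\qquad(w,c)\mapsto\bigl((\ell_\gamma(w),\ell'_\gamma(w)),\,c(\gamma)\bigr)
\]
is a homomorphism. It is surjective, as one sees by taking constant functions.

\emph{The group $Q$.}
Let $\calM$ be the set of monomials of degree at most $13q$ on $[s]^s$. Write $|F|^2P_0=2^\nu d$ with $d$ odd, and put
\[
Q=(\bbZ/2^{\nu+2}\bbZ)^{\calM\times[2]}.
\]
For $(z,j)\in I$, let $g_{(z,j)}\in Q$ have coordinate $|F|^2M(z)$ at $(M,j)$ for each $M\in\calM$, and all other coordinates $0$. Write $P_y=\sum_Ma_{y,M}M$ with integer coefficients, and for $(y,j)\in I$ define the homomorphism
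\[
\xi_{(y,j)}\colon Q\to\bbZ/2^{\nu+2}\bbZ,\qquad x\mapsto\sum_Ma_{y,M}\,x_{(M,j)}.
\]
Then $\xi_{(y,j)}(g_{(z,j')})$ equals $|F|^2P_y(z)$ if $j=j'$, and $0$ otherwise. Hence
\begin{equation}\label{EqnZero}
\xi_{(y,j)}(g_{(z,j')})=0\quad\text{if $(y,j)\neq(z,j')$ and $\|\delta(y,z)\|\leqslant6$.}
\end{equation}
In particular, $\xi_\alpha(g_\beta)=\xi_\beta(g_\alpha)=0$ for the indices of any test. For $\mu\in I$, let $k_\mu(x)=\lfloor\xi_\mu(x)/2^\nu\rfloor\in\bbZ/4\bbZ$, and let $h_\mu(x)\in\bbF_2$ be its parity. Since $\xi_\mu(g_\mu)=2^\nu d$, we have
\begin{equation}\label{EqnStep}
k_\mu(x+g_\mu)=k_\mu(x)+d,\qquad h_\mu(x+g_\mu)=h_\mu(x)+1.
\end{equation}

\emph{The structure $X$.}
Let $V=Q\times F$ and $Y=Q\times D$. For each test $\gamma$, extend $\pi_\gamma$ to the map $V\to Y$ sending $(x,a)$ to $(x,\pi_\gamma(a))$, and define permutations of $Y$ by
\[
\sigma_\gamma\colon(x,u)\mapsto(x+g_\alpha,u),\qquad
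\sigma'_\gamma\colon(x,u)\mapsto(x+g_\beta,\kappa^{h_\alpha(x)}u).
\]
We also write $\kappa$ for the permutation $(x,u)\mapsto(x,\kappa u)$, which commutes with both. By~\eqref{EqnStep},
\begin{equation}\label{EqnComm}
\sigma_\gamma\sigma'_\gamma=\sigma'_\gamma\sigma_\gamma\kappa.
\end{equation}
Let $X$ be the structure on $V$ with the following relations:
\begin{enumerate}[{\rm(i)}]
\item the relation $E_0$ consisting of all pairs $((x,a),(x,a'))$;
\item for each standard generator $\varepsilon$ of $Q$, the relation consisting of all pairs $((x,a),(x+\varepsilon,a'))$;
\item for each test $\gamma$, the relation $E_\gamma$ consisting of the pairs $(v,v')$ such that $\sigma_\gamma$ maps $\pi_\gamma(v)$ to $\pi_\gamma(v')$, and the relation $E'_\gamma$ defined in the same way by $\sigma'_\gamma$.
\end{enumerate}
The relations in~(i) and~(ii) are preserved exactly by the permutations of $V$ that induce a translation on $Q$. The out-neighbourhoods of $E_\gamma$ are the fibres of $\pi_\gamma\colon V\to Y$. Therefore a permutation of $V$ lies in $\Aut(X)$ if and only if
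\begin{equation}\label{EqnAut}
\begin{minipage}{0.8\textwidth}
it induces a translation on $Q$, and for each test $\gamma$ it induces through $\pi_\gamma$ a permutation of $Y$ that commutes with $\sigma_\gamma$ and $\sigma'_\gamma$.
\end{minipage}
\end{equation}

\subsection{Vertex-transitivity}
The key lemma says that the $Z$-coordinate can be adjusted for every test separately, although for large $s$ the number of tests far exceeds $\dim Z$.

Let $\gamma=(z,z',\tau)$ be a test. A function on $Q$ is \emph{$\gamma$-invariant} if it is invariant under translation by $g_\alpha$ and by $g_\beta$. A word $y\in\calW$ is \emph{visible} from $\gamma$ if $\|\delta(y,z)\|\leqslant4$. Note that $z$ and $z'$ are visible. A function $Q\to\bbF_2$ is \emph{$\gamma$-local} if it is a sum of functions each of which, for some visible $y$, depends only on the values $\xi_{(p,j)}(x)$ with $p\in\{y,z,z'\}$ and $j\in[2]$.

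\begin{lemma}\label{LemIsolate}
For each test $\gamma$, let $f_\gamma\colon Q\to\bbF_2$ be a $\gamma$-local function. Then there is a map $\psi\colon Q\to Z$ such that, for every test $\gamma$, the function $x\mapsto\psi(x)(\gamma)+f_\gamma(x)$ is $\gamma$-invariant.
\end{lemma}

\begin{proof}
By linearity we may assume that only one function $f_\gamma$ is nonzero, where $\gamma=(z,z',\tau)$, and that it depends only on the $\xi_{(p,j)}(x)$ with $p\in\{y,z,z'\}$ for a single visible word $y$. If $\delta(y,z)\geqslant3$, let $J$ be a set of three positions in which $y$ and $z$ differ. Otherwise let $J$ be empty. Let $\zeta\colon\calT\to\bbF_2$ be the indicator function of the tests $\gamma_1=(z_1,z_1',\tau_1)$ such that $\tau_1=\tau$, the word $z_1$ agrees with $z$ on $J$, and
\[
\delta(z,z_1)\equiv0,\qquad\delta(z',z_1')\equiv0,\qquad\delta(y,z_1)\equiv\delta(y,z)\pmod q.
\]
By Lemma~\ref{LemLucas}, $\zeta$ has degree at most $1+3+3(q-1)\leqslant4q$. Thus $\zeta\in Z$, and clearly $\zeta(\gamma)=1$. We take $\psi(x)=f_\gamma(x)\zeta$. It suffices to show that $f_\gamma$ is $\gamma_1$-invariant whenever $\gamma_1\neq\gamma$ and $\zeta(\gamma_1)=1$.

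If $z_1=z$, then $\delta(z',z_1')\leqslant4<q$, which forces $z_1'=z'$ and $\gamma_1=\gamma$. Hence $\delta(z,z_1)\geqslant q\geqslant8$. Let $p\in\{y,z,z'\}$. The congruences give $\|\delta(p,z_1)\|\leqslant4$. Moreover, $\delta(p,z_1)\geqslant3$: this follows from the triangle inequality if $\delta(p,z)\leqslant2$, and otherwise $p=y$ and it follows from the choice of $J$. Since $\delta(z_1,z_1')\leqslant2$, both words $p_1\in\{z_1,z_1'\}$ satisfy $p_1\neq p$ and $\|\delta(p,p_1)\|\leqslant6$. By~\eqref{EqnZero}, each $\xi_{(p,j)}$ is $\gamma_1$-invariant, and so is $f_\gamma$.
\end{proof}

\begin{proposition}\label{PropTrans}
The group $\Aut(X)$ is transitive on $V$.
\end{proposition}

\begin{proof}
Right multiplication by elements of $F$ satisfies~\eqref{EqnAut}. So it suffices to find, for each $x_0\in Q$, an automorphism inducing translation by $x_0$. For a test $\gamma$, the function $h_\alpha(x)+h_\alpha(x+x_0)$ is $\gamma$-invariant by~\eqref{EqnZero} and~\eqref{EqnStep}. Apply Lemma~\ref{LemIsolate} to the functions
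\[
f_\gamma(x)=h_\beta(x)\bigl(h_\alpha(x)+h_\alpha(x+x_0)\bigr).
\]
The resulting map $\psi$ satisfies
\[
\psi(x+g_\alpha)(\gamma)=\psi(x)(\gamma),\qquad
\psi(x+g_\beta)(\gamma)=\psi(x)(\gamma)+h_\alpha(x)+h_\alpha(x+x_0).
\]
These equations say that $(x,u)\mapsto(x+x_0,\kappa^{\psi(x)(\gamma)}u)$ commutes with $\sigma_\gamma$ and $\sigma'_\gamma$. Hence $(x,(w,c))\mapsto(x+x_0,(w,c+\psi(x)))$ satisfies~\eqref{EqnAut}.
\end{proof}

\subsection{Regular subgroups from colourings}

\begin{proposition}\label{PropYes}
Let $\chi$ be a colouring of $\Sigma^*$ by the nonzero vectors of $\bbF_2^2$. Then there is a permutation $\Theta_\chi$ of $V$ that maps $X$ to a structure $X_\chi$ invariant under right multiplication by $Q\times F$. Moreover, $X_\chi$ determines $\chi$.
\end{proposition}

\begin{proof}
For each $y\in\calW$, choose $T_y\in\GL_2(2)$ with first column $\chi(y)$. Put
\[
w_{(y,j)}=\bigl((T_y)_{1j}\,p_y,\ (T_y)_{2j}\,p_y\bigr)\in W,\qquad
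\varphi(x)=\sum_{\mu\in I}h_\mu(x)\,w_\mu.
\]
Fix a test $\gamma=(z,z',\tau)$, and let $t_\mu=(\ell_\gamma(w_\mu),\ell'_\gamma(w_\mu))\in\bbF_2^2$ for $\mu\in I$.

We first check that $t_\alpha$ and $t_\beta$ are linearly independent. For $y\in\{z,z'\}$ we have $p_y(z)=p_y(z')=1$. Hence, if $\tau\leqslant5$, the rows of the matrix with columns $t_\alpha$ and $t_\beta$ are two of the three nonzero vectors given by the rows of $T_{z'}$ and their sum. If $\tau=6$, then $t_\alpha=\chi(z)$ and $t_\beta=\chi(z')$. In both cases the vectors are independent. Thus the elements $b=(t_\alpha,0)$ and $b'=(t_\beta,0)$ of $D$ have commutator $\kappa$. As $D$ has exponent $4$, we may define
\[
A(x)=b^{k_\alpha(x)}\,b'^{\,k_\beta(x)}\in D.
\]
By~\eqref{EqnZero} and~\eqref{EqnStep}, and since $d$ is odd,
\begin{equation}\label{EqnA}
A(x+g_\alpha)=b^dA(x),\qquad A(x+g_\beta)=\kappa^{h_\alpha(x)}\,b'^{\,d}A(x).
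\end{equation}

Next suppose that $t_\mu\neq0$, where $\mu=(y,j)$. Then $p_y(z)=1$ or $p_y(z')=1$, so $y$ is visible from $\gamma$. If also $\mu\notin\{\alpha,\beta\}$, then $h_\mu$ is $\gamma$-invariant by~\eqref{EqnZero}. Hence
\[
t(x)=\sum_{\mu\notin\{\alpha,\beta\}}h_\mu(x)\,t_\mu
\]
is $\gamma$-invariant. Writing $A(x)=((A_1(x),A_2(x)),A_3(x))$, we have
\[
A(x)\,(t(x),0)=\bigl((\ell_\gamma(\varphi(x)),\ell'_\gamma(\varphi(x))),\,f_\gamma(x)\bigr),
\]
where $f_\gamma(x)=A_3(x)+A_1(x)\,t(x)_2$. The function $A$ depends only on $\xi_\alpha$ and $\xi_\beta$, and only visible words contribute to $t(x)$. So $f_\gamma$ is $\gamma$-local.

Let $\psi$ be given by Lemma~\ref{LemIsolate} for these functions $f_\gamma$, and let $\theta(x)=(\varphi(x),\psi(x))\in F$. Then, for each test $\gamma$,
\[
\pi_\gamma(\theta(x))=A(x)B(x),\qquad\text{where }B(x)=\bigl(t(x),\,\psi(x)(\gamma)+f_\gamma(x)\bigr),
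\]
and $B$ is $\gamma$-invariant. Define $\Theta_\chi\colon(x,a)\mapsto(x,\theta(x)a)$. This permutation preserves the relations in~(i) and~(ii) of the definition of $X$. Through $\pi_\gamma$ it induces the permutation $(x,u)\mapsto(x,A(x)B(x)u)$ of $Y$. By~\eqref{EqnA}, the latter conjugates $\sigma_\gamma$ and $\sigma'_\gamma$ to
\[
(x,u)\mapsto(x+g_\alpha,\,b^du)\qquad\text{and}\qquad(x,u)\mapsto(x+g_\beta,\,b'^{\,d}u),
\]
respectively. These are left multiplications in the group $Q\times D$, and so they commute with all right multiplications. As $\pi_\gamma$ is a homomorphism, every relation of $X_\chi$ is invariant under right multiplication by $Q\times F$.

Finally, for a test $(z,z',6)$, the image of $E_\gamma$ determines $b^d$, whose component in $\bbF_2^2$ is $\chi(z)$. Since $\Sigma^*$ has no isolated vertex, $X_\chi$ determines $\chi$.
\end{proof}

\subsection{Colourings from regular subgroups}
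The factor $|F|^2$ in the definition of $g_\mu$ allows us to treat all regular subgroups at once, whatever their isomorphism type.

\begin{proposition}\label{PropNo}
If $\Aut(X)$ has a regular subgroup, then $\Sigma^*$ is $3$-colourable.
\end{proposition}

\begin{proof}
Let $R\leqslant\Aut(X)$ be regular. Then $R$ is a $2$-group, and by~\eqref{EqnAut} it induces the group of all translations on $Q$, with kernel of order $|F|$. Each $g_\mu$ lies in $|F|^2Q$. By Lemma~\ref{LemCentral}, there is therefore a central element $r_\mu$ of $R$ that induces translation by $g_\mu$. Let $(g_\mu,(w_\mu,c_\mu))$ be the image of the identity element of $Q\times F$ under $r_\mu$.

Fix a test $\gamma$, and let $t_\mu=(\ell_\gamma(w_\mu),\ell'_\gamma(w_\mu))$. We claim that $t_\alpha$ and $t_\beta$ are linearly independent. Let $R$ act on $Y$ through $\pi_\gamma$, and write $\sigma=\sigma_\gamma$ and $\sigma'=\sigma'_\gamma$. This action is transitive, so its centralizer in $\Sym(Y)$ is semiregular. The centralizer contains $\sigma$ and $\sigma'$ by~\eqref{EqnAut}, and $\kappa$ by~\eqref{EqnComm}. It also contains the permutations induced by $r_\alpha$ and $r_\beta$, which we denote by the same letters and which commute with $\sigma$ and $\sigma'$. Two elements of the centralizer are equal if they agree on the identity element of $Q\times D$. There are three cases to exclude.
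\begin{itemize}
\item If $t_\alpha=0$, then $r_\alpha\in\{\sigma,\sigma\kappa\}$.
\item If $t_\beta=0$, then $r_\beta\in\{\sigma',\sigma'\kappa\}$.
\item If $t_\alpha=t_\beta$, then $r_\alpha\sigma'\in\{r_\beta\sigma,r_\beta\sigma\kappa\}$.
\end{itemize}
In each case $\sigma$ commutes with $\sigma'$, contrary to~\eqref{EqnComm}. This proves the claim.

For $y\in\calW$, define $\chi(y)=(\ell_{y,1}(w_{(y,1)}),\ell_{y,2}(w_{(y,1)}))$. Let $z$ and $z'$ be adjacent in $\Sigma^*$, and for a functional $\ell$ on $W$ put
\[
\rho(\ell)=\bigl(\ell(w_{(z',1)}),\ \ell(w_{(z',2)})\bigr).
\]
By the claim, $\rho(\ell_\gamma)$ and $\rho(\ell'_\gamma)$ are distinct and nonzero for the tests $\gamma=(z,z',\tau)$ with $\tau\leqslant5$. Row~1 of Table~\ref{Tab} shows that $\rho(\ell_{z,1})$, $\rho(\ell_{z,2})$ and $\rho(\ell_{z,3})$ are the three nonzero vectors. Rows~2 and~3 then give $\rho(\ell_{z',1})=\rho(\ell_{z,1})$, and rows~4 and~5 give $\rho(\ell_{z',2})=\rho(\ell_{z,2})$. Consequently, in row~6 we have $t_\alpha=\chi(z)$ and $t_\beta=\chi(z')$. So $\chi(z)$ and $\chi(z')$ are distinct and nonzero, and $\chi$ is a $3$-colouring.
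\end{proof}

\subsection{Proof of Theorem~\ref{ThmGraph} and Corollary~\ref{CorLower}}

\begin{proof}[Proof of Theorem~$\ref{ThmGraph}$]
Let $s=2s_0+1\geqslant7$ be least such that $s^{s_0}\geqslant N$, so that $s\log s=O(\log N)$. After adding isolated vertices to $\Sigma$, we are in the situation of Hypothesis~\ref{Hyp}.

Apart from $E_0$, the structure $X$ has $m=2|\calM|+2|\calT|$ relations, and all valencies are $|F|$ or $|F|/8\geqslant2$. Counting monomials of degree $2$ gives $2|\calM|\geqslant s^3$, while $|\calT|\leqslant6s^{2s}$. Hence
\[
|Q|\geqslant4^{2|\calM|}>4m+6,
\]
and Lemma~\ref{LemGraph} applies with $\Delta=|F|$. Take $\Gamma=\Gamma(X)$ and $R=Q\times F\times C$. By Proposition~\ref{PropTrans}, $\Gamma$ is vertex-transitive. Part~(a) follows from Lemma~\ref{LemLocal} and Proposition~\ref{PropYes}. Part~(b) follows from Lemmas~\ref{LemGraph} and~\ref{LemLocal} and Proposition~\ref{PropNo}.

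It remains to bound $n=|Q||F|(4m+4)\leqslant|Q|^2|F|$. The numbers $|\calM|$, $\dim W$ and $\dim Z$ are at most $2^{O(q\log s)}$, by the bound on the number of monomials. Also $\nu\leqslant2\log|F|+13q\log s$ and $\log|Q|=2|\calM|(\nu+2)$. Thus $\log n\leqslant2^{O(q\log s)}$, where
\[
q\log s=O(\sqrt s\log s)=O(\sqrt{\log N\log\log N}).
\]
The sets $\calW$, $\calT$, $\calM$, $F$ and $Q$ all have size at most $n$, and the coefficients $a_{y,M}$ are found by expanding~\eqref{EqnPoly}. So $\Gamma$ and $R$ can be written down in time polynomial in $n$.
\end{proof}

Note that $n\geqslant N$ in this construction. We record that, for an absolute constant $c>0$ and all large $N$,
\begin{equation}\label{EqnSize}
(\log n)^{c\Lambda(n)}\leqslant\sqrt N.
\end{equation}
Indeed, $x=\log\log n$ satisfies $x\leqslant c_0\sqrt{\log N\log\log N}$ for some constant $c_0\geqslant1$. As $x^2/\log x$ is increasing for large $x$, we obtain $x^2/\log x\leqslant2c_0^2\log N$. This gives~\eqref{EqnSize} with $c=1/(4c_0^2)$.

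\begin{proof}[Proof of Corollary~$\ref{CorLower}$]
In Theorem~\ref{ThmGraph} we have $\log n=N^{o(1)}$. Hence $\Gamma$ and $R$ can be found in time $2^{N^{o(1)}}$, and by~\cite{Babai2016} so can generators of $\Aut(\Gamma)$. A quasipolynomial algorithm for any of the stated problems would then decide $3$-colourability in time $2^{N^{o(1)}}$. As $3$-colourability is $\NP$-complete, this proves~(a). By~\eqref{EqnSize}, an algorithm as in~(b) would decide $3$-colourability in time $2^{O(\sqrt N)}$, contrary to the Exponential Time Hypothesis.
\end{proof}

\section{Exact factorizations of permutation groups}\label{SecGroup}

A permutation group need not be the full automorphism group of a graph, and this freedom allows a reduction of polynomial size. The notation in this section is independent of Section~\ref{SecGraph}.

\subsection{Example}
Let $\Sigma$ be a graph with $N$ vertices, none of them isolated, and let $d\geqslant6$ be least such that $2^d\geqslant N$. Identify the vertices of $\Sigma$ with distinct $d$-subsets of $[2d]$. Let $\calP$ be the set of ordered pairs $(u,v)$ of equal or adjacent vertices, and for such a pair put $\epsilon_{uv}=0$ if $u=v$ and $\epsilon_{uv}=1$ otherwise.

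\begin{lemma}\label{LemInner}
The graph $\Sigma$ is $3$-colourable if and only if there are vectors $t_u,t'_u\in\bbF_2^2$, for the vertices $u$, such that $t_u\cdot t'_v=\epsilon_{uv}$ for all $(u,v)\in\calP$.
\end{lemma}

\begin{proof}
Given a colouring $u\mapsto t_u$ by nonzero vectors, let $t'_u$ be the unique nonzero vector orthogonal to $t_u$. Conversely, given the vectors, adjacent vertices satisfy $t_u\cdot t'_v=1$ and $t_v\cdot t'_v=0$. Hence $t_u\neq0$ and $t_u\neq t_v$.
\end{proof}

Let $U=\bbF_2^{2d+1}$, with standard basis $\varepsilon_0,\dots,\varepsilon_{2d}$. We write functions of $x,y\in U$ as multilinear polynomials, with $x_A=\prod_{i\in A}x_i$ and $y_B=\prod_{j\in B}y_j$, and we write $[x_Ay_B]f$ for the coefficient of $x_Ay_B$ in $f$. The operator $\partial_i$ given by $\partial_if(x)=f(x+\varepsilon_i)+f(x)$ is the formal derivative with respect to $x_i$.

\begin{example}\label{Exa}
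Let $\Omega=U\times U\times\bbF_2^2\times\bbF_2$. Let $G^+$ be the set of permutations
\[
r=(g,h,a,b,e)\colon(x,y,w,c)\mapsto\bigl(x+g,\ y+h,\ w+a(x),\ c+b(y)\cdot w+e(x,y)\bigr),
\]
where $g,h\in U$, the maps $a,b\colon U\to\bbF_2^2$ have degree at most $d$, and $e$ is a sum of monomials $x_Ay_B$ with $|A|,|B|\leqslant d+1$ and $|A|+|B|\leqslant2d+1$. The product $rr'$ has parameters $g+g'$, $h+h'$ and
\begin{equation}\label{EqnProd}
\begin{gathered}
a(x)+a'(x+g),\qquad b(y)+b'(y+h),\\
e(x,y)+e'(x+g,y+h)+b'(y+h)\cdot a(x).
\end{gathered}
\end{equation}
Hence $G^+$ is a $2$-group. It has derived length at most $3$, as is shown by the normal subgroups defined by $g=h=0$ and by $g=h=0$, $a=b=0$. By~\eqref{EqnProd}, the coefficient in $e$ of each monomial of degree $2d+1$ is a homomorphism $G^+\to\bbF_2$. So the conditions
\begin{equation}\label{EqnCond}
[x_uy_0y_v]e=0,\qquad[x_0x_uy_v]e=\epsilon_{uv}h_0\qquad\text{for all }(u,v)\in\calP
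\end{equation}
define a subgroup $G$ of $G^+$. All values of $(g,h)$ occur in $G$, as do all elements with $g=h=0$, $b=0$ and $a,e$ constant. Thus $G$ is transitive of degree $n=2^{4d+5}$, which is polynomial in $N$. Bases of the three abelian factors above give generators of $G$ in polynomial time.
\end{example}

\subsection{Proof of Theorem~\ref{ThmGroup}}

\begin{lemma}\label{LemGroupYes}
If $\Sigma$ is $3$-colourable, then $G$ has an elementary abelian regular subgroup.
\end{lemma}

\begin{proof}
Take vectors as in Lemma~\ref{LemInner}, and put
\[
\varphi(x)=x_0\sum_ut_ux_u,\qquad\psi(y)=y_0\sum_vt'_vy_v.
\]
Let $\Phi$ be the permutation $(x,y,w,c)\mapsto(x,y,w+\varphi(x),c+\psi(y)\cdot w)$. If $\tau$ is the translation of $\Omega$ by $(g,h,w_0,c_0)$, then $\Phi^{-1}\tau\Phi=(g,h,a,b,e)$ with
\begin{gather*}
a(x)=\varphi(x)+\varphi(x+g)+w_0,\qquad b(y)=\psi(y)+\psi(y+h),\\
e(x,y)=b(y)\cdot\varphi(x)+\psi(y+h)\cdot w_0+c_0.
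\end{gather*}
These satisfy the degree bounds for $G^+$, and $[x_uy_0y_v]e=0$. Since $[y_v]b=h_0t'_v$, we also have $[x_0x_uy_v]e=(t_u\cdot t'_v)h_0$. Thus~\eqref{EqnCond} holds, and $G$ contains a conjugate of the group of translations.
\end{proof}

\begin{lemma}\label{LemGroupNo}
If $G$ has a regular subgroup, then $\Sigma$ is $3$-colourable.
\end{lemma}

\begin{proof}
Let $R\leqslant G$ be regular, and let $K$ be the kernel of its action on $U\times U$. Then $|K|=8$, and all values of $(g,h)$ occur in $R$. We denote the parameters of an element $r$ by $a_r$, $b_r$ and $e_r$. We first show that
\begin{equation}\label{EqnKernel}
\deg a_k\leqslant2\quad\text{and}\quad[x_uy_v]e_k=0\qquad\text{for all $k\in K$ and all vertices $u,v$.}
\end{equation}
A $2$-group acts unitriangularly on any $\bbF_2$-module. Hence a translation-invariant space of dimension at most $3$ is annihilated by every product of three operators $\partial_i$, and the same holds inside a quotient of the space of functions by a translation-invariant subspace.

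Let $k\in K$ and $r\in R$, where $r$ induces translation by $(g,h)$, and write $kr=rk'$ with $k'\in K$. By~\eqref{EqnProd}, we have $a_k(x)=a_{k'}(x+g)$, and $k\mapsto a_k$ is a homomorphism on $K$. So the maps $a_k$ form a translation-invariant space of dimension at most $3$, whence $\deg a_k\leqslant2$. Similarly $\deg b_k\leqslant2$. Let $L$ be the span of the monomials $x_Ay_B$ with $|A|\leqslant2$ or $|B|\leqslant2$. This space is translation-invariant. Now~\eqref{EqnProd} shows that $k\mapsto e_k+L$ is a homomorphism on $K$ and that
\[
e_k(x,y)+e_{k'}(x+g,y+h)=b_r(y)\cdot a_k(x)+b_{k'}(y+h)\cdot a_r(x)\in L.
\]
Therefore $\partial_i\partial_j\partial_le_k\in L$ for all $i,j,l$. Take distinct $i,j,l\in u$. The coefficient of $x_{u\setminus\{i,j,l\}}y_v$ in this derivative is $[x_uy_v]e_k$, and it vanishes because $d-3\geqslant3$. This proves~\eqref{EqnKernel}.

Choose $r_i\in R$ with $(g,h)=(\varepsilon_i,0)$ for $0\leqslant i\leqslant2d$, and $r'\in R$ with $(g,h)=(0,\varepsilon_0)$. Then $r_ir'=k_ir'r_i$ with $k_i\in K$. Comparing the parameters $a$ gives $\partial_ia_{r'}=a_{k_i}$ for every $i$, and so $\deg a_{r'}\leqslant3$. Now put $r=r_0$ and $k=k_0$, and compare the parameters $e$ in $rr'=kr'r$. This gives
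\begin{multline*}
\bigl(e_{r'}(x+\varepsilon_0,y)+e_{r'}(x,y)\bigr)+\bigl(e_r(x,y+\varepsilon_0)+e_r(x,y)\bigr)+b_{r'}(y)\cdot a_r(x)\\
=e_k(x,y)+b_r(y+\varepsilon_0)\cdot a_{r'}(x)+b_{r'r}(y)\cdot a_k(x).
\end{multline*}
Let $(u,v)\in\calP$. The coefficient of $x_uy_v$ on the right is $0$, by~\eqref{EqnKernel} and since $\deg a_{r'}<d$. By~\eqref{EqnCond}, its coefficients in the two brackets on the left are $\epsilon_{uv}$ and $0$. Thus the vectors $t_u=[x_u]a_r$ and $t'_v=[y_v]b_{r'}$ satisfy $t_u\cdot t'_v=\epsilon_{uv}$, and Lemma~\ref{LemInner} applies.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{ThmGroup}$]
A regular subgroup of a group of degree $n$ is certified by the list of its $n$ elements, as membership in a permutation group can be tested in polynomial time (see~\cite{Seress}). So both problems lie in $\NP$. Example~\ref{Exa} and Lemmas~\ref{LemGroupYes} and~\ref{LemGroupNo} reduce $3$-colourability to each of them in polynomial time.
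\end{proof}

\begin{proof}[Proof of Corollary~$\ref{CorAlt}$]
The group $G^+$ is generated by the elements in which only one of $g,h,a,b,e$ is nonzero. Each of these is an involution moving a multiple of $4$ points. Hence $G\leqslant\A_n$, and $\A_n=G\A_{n-1}$ as $G$ is transitive. A regular subgroup $H_0$ of $G$ gives the exact factorization $\A_n=H_0\A_{n-1}$.

Conversely, let $\A_n=H_0K_0$ be exact, with $H_0\leqslant G$ and $K_0\leqslant\A_{n-1}$. Then $|\A_{n-1}:K_0|$ is a power of $2$. By~\cite[Theorem~1]{Guralnick}, for $l\geqslant9$ a proper subgroup of prime power index in $\A_l$ has index $l$. Since $n-1$ is odd, it follows that $K_0=\A_{n-1}$, and so $H_0$ is regular. Lemmas~\ref{LemGroupYes} and~\ref{LemGroupNo} now give the result.
\end{proof}

\section{Conjugacy classes of regular subgroups}\label{SecCount}

\subsection{Proof of Theorem~\ref{ThmCount}}
Let $s=2s_0+1$ be large, and let $\Sigma$ be the graph with $N=s^{s_0}$ vertices and no edges. Let $\Gamma$ and $R$ be as in the proof of Theorem~\ref{ThmGraph}. By Lemma~\ref{LemLocal}, the graph $\Sigma^*$ has at least $3^N$ colourings $\chi$. For each of them, Proposition~\ref{PropYes} gives an isomorphism from $\Gamma$ to $\Gamma(X_\chi)=\Cay(R,S_\chi)$ for some $S_\chi\subseteq R$. The set $S_\chi$ determines $X_\chi$, and hence $\chi$. Let $R_\chi$ be the regular subgroup of $\Aut(\Gamma)$ that corresponds to $R$ under this isomorphism.

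Suppose that $R_\chi$ and $R_{\chi'}$ are conjugate in $\Aut(\Gamma)$. Then some isomorphism from $\Cay(R,S_\chi)$ to $\Cay(R,S_{\chi'})$ normalizes the right regular representation of $R$. After composing it with a right multiplication, we may assume that it fixes $1$. It is then an automorphism of $R$ that maps $S_\chi$ to $S_{\chi'}$. Since $R$ is generated by at most $\log n$ elements, $|\Aut(R)|\leqslant2^{(\log n)^2}=2^{o(N)}$. So the subgroups $R_\chi$ lie in at least $3^N/2^{o(N)}\geqslant2^N$ conjugacy classes, and the theorem follows from~\eqref{EqnSize}.\qed

\subsection{Private information retrieval}
In a \emph{two-server private information retrieval scheme}, each of two servers holds the same string of $r$ bits. A user learns the $i$th bit by exchanging messages with them, in such a way that the message received by either server has a distribution independent of $i$. Dvir and Gopi~\cite{DG} gave such a scheme with $2^{O(\sqrt{\log r\log\log r})}$ bits of communication. The scheme below has the group-based form of queries studied by Razborov and Yekhanin~\cite{RY}.

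\begin{proposition}\label{PropPIR}
Let $R$ be a group of order $n$, and suppose that a graph $\Gamma$ is isomorphic to $\Cay(R,S)$ for at least $(n+1)^r$ subsets $S$ of $R$. Then there is a two-server private information retrieval scheme for $r$ bits with $4\lceil\log n\rceil$ bits of communication.
\end{proposition}

\begin{proof}
By Sauer's lemma~\cite{Sauer}, a family of more than $\sum_{j<r}\binom nj$ subsets of $R$ realizes every possible intersection with some $r$-subset $\{g_1,\dots,g_r\}$. For each string, fix a set $S$ in the given family that contains $g_i$ exactly when the $i$th bit is $1$, and fix an isomorphism from $\Cay(R,S)$ to $\Gamma$. The user chooses $x\in R$ uniformly at random, and sends $x$ to one server and $g_ix$ to the other. Each message is uniformly distributed. Each server returns the image of its message under the isomorphism. The two answers are adjacent in $\Gamma$ exactly when the $i$th bit is $1$.
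\end{proof}

Applied to the graphs in Theorem~\ref{ThmCount}, this recovers the bound of Dvir and Gopi. Conversely, replacing $c\Lambda(n)$ in Theorem~\ref{ThmCount} by a function of larger order would improve their bound. In particular, a version of Theorem~\ref{ThmGraph} with $n$ polynomial in $N$, in which distinct colourings still give distinct connection sets, would yield a scheme with logarithmic communication.

\end{document}
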